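# A Logarithmic Approximation in Polynomial Time for Connected Submodular Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

*Connected Submodular Maximization* (**CSM**) asks for a tree with at most $k$ edges whose vertices maximize a monotone submodular function. A logarithmic approximation has so far required quasi-polynomial time. In polynomial time, the best factors are $\Omega(1/\log^{2+\varepsilon} n)$ and $\Omega(\varepsilon^3/r^\varepsilon)$, where $n$ is the number of vertices and $r$ is the radius of an optimal tree.

We give a deterministic polynomial time $\Omega(1/\log r)$-approximation for **CSM**. Under known hardness assumptions, this is optimal up to a doubly logarithmic factor. It follows from a polynomial time $\Omega(1/\log k)$-approximation for *Submodular Orienteering* in directed graphs, where $k$ is the number of vertices on an optimal walk. This matches the guarantee of the quasi-polynomial time recursive greedy algorithm of Chekuri and Pál. The previous polynomial time factor was $2^{-O(\sqrt{\log n\log\log n})}$. We also give an $\Omega(\varepsilon^2/k^\varepsilon)$-approximation for rooted out-trees in directed graphs that allows arbitrary costs and never exceeds the budget. This answers two questions of Cervenjak et al.

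## 1 Introduction

An instance of **CSM** consists of an undirected graph $G=(V,E)$ on $n$ vertices, a non-negative monotone submodular function $f$ on $V$, and an integer $k$. We seek a tree with at most $k$ edges whose vertex set has maximum value. In the directed variant (**DCSM**) the solution is an out-tree, and in the directed rooted variant (**DRCSM**) its root is prescribed. *Submodular Tree Orienteering* (**STO**) extends **DRCSM** with costs and a budget. *Submodular Orienteering* (**SO**) is the analogous problem for walks.

These problems arise when resources with diminishing returns must stay connected. Examples include placing wireless routers [19], finding mutated gene pathways [23], and routing an agent that gathers information [20].

**Approximation Algorithms.** Chekuri and Pál [7] gave an $\Omega(1/\log k)$-approximation for **SO**, and Ghuge and Nagarajan [14] gave an $\Omega(\log\log k/\log k)$-approximation for **STO**. Both take quasi-polynomial time, and polynomial time algorithms have stayed well behind. For **CSM**, tree embeddings give $\Omega(1/\log^{2+\varepsilon}n)$ [4, 18]. For **SO**, Rohwedder and Zenklusen [21] recently obtained $\Omega(1/n^\varepsilon)$, and Rohwedder [20] improved this to $2^{-O(\sqrt{\log n\log\log n})}$.

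**Radius-Sensitive Approximation Algorithms.** Let $r\le k$ be the radius of an optimal tree. Cervenjak, Gan, Kakimura, Umboh, and Wirth [5] improved the factor for **CSM** from $\Omega(1/r)$ [17, 23] to $\Omega(\varepsilon^3/r^\varepsilon)$. Their result extends to **DCSM**, but for **DRCSM** it exceeds the size constraint. They asked whether this violation can be avoided, whether costs can be handled, and whether factors of this polynomial form are tight for **CSM**.

### 1.1 Our Contributions

All our algorithms are deterministic and return feasible solutions. When edges have costs, $k$ denotes the number of edges of an optimal tree.

**Theorem 1.1.** *In undirected graphs, with or without a prescribed root, **CSM** has a polynomial time $\Omega(1/\log r)$-approximation. With non-negative edge costs and a budget, it has a polynomial time $\Omega(1/\log k)$-approximation.*

Theorem 1.1 follows from our main result.

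**Theorem 1.2.** *There is a polynomial time algorithm that, given an instance of **SO** in a directed graph and an integer $k\le n$, returns a feasible walk of value $\Omega(1/\log k)\cdot f(Q)$ for every set $Q$ of at most $k$ vertices lying on a feasible walk. In particular, **SO** has a polynomial time $\Omega(1/\log n)$-approximation.*

The exponent of the running time is an absolute constant. Under the assumptions of Grandoni et al. [15], neither problem has an $\omega(\log\log n/\log n)$-approximation (see [8] and Proposition 4.3). We do not close the remaining $\log\log n$ gap.

A separate algorithm handles directed trees.

**Theorem 1.3.** *For every $\varepsilon\in(0,1]$, **STO** with non-negative arc and vertex costs has an $\Omega(\varepsilon^2/k^\varepsilon)$-approximation that runs in time $(n/\varepsilon)^{O(1/\varepsilon)}$. For **DCSM** and **DRCSM**, the factor improves to $\Omega(\varepsilon^2/r^\varepsilon)$.*

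### 1.2 Technical Overview

**Following the Optimal Walk.** Fix a unit of value $\theta$. Call a sequence of vertices a *partial solution* if its first $i$ entries have value at least $i\theta$, for every $i$. Partial solutions form a tree of exponential size under the prefix order, and we want to find one with $J\approx k$ entries.

The analysis moves along the optimal walk while holding a partial solution, and appends the current vertex whenever it can. If the algorithm discarded the resulting sequence, the analysis switches to a stored sequence with the same last vertex, length, and number of entries. A switch that changes the last $D$ entries costs $O(D\theta)$. So it suffices to store polynomially many sequences such that every walk has total switching distance $O(J\log J)$.

**Track.** We give each entry of a sequence a bonus, which is roughly the logarithm of the number of stored sequences that share the nearby prefix. The sum of the bonuses is a potential of size $O(J\log J)$. We discard a sequence only if a stored one has higher potential by a margin proportional to their distance. The potential then pays for all switches.

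The difficulty is to keep the stored set small, since many similar branches might grow side by side without any of them getting ahead. We explore one branch at a time and raise its bonus only when a single pass over it produces many new sequences. The work of unproductive passes is undone before the next pass. This forces competing survivors to have increasing potentials, so there are few of them.

**MenuTree.** For directed trees, we split the optimum into few pieces and recurse. Each possible piece prepares a *menu* of alternative solutions whose union has large value. A partial solution of small value cannot make every item on a menu redundant. We can therefore choose the shape of the tree by exact dynamic programming on costs, and only afterwards choose the items.

### 1.3 Paper Structure

Section 2 gives preliminaries. Section 3 presents Track, and Section 4 derives Theorems 1.1 and 1.2 from it. Section 5 presents MenuTree. Sections 6 and 7 discuss related work and open problems.

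## 2 Preliminaries

**Submodular Functions.** We access $f$ through a value oracle and write $f(A\mid B)=f(A\cup B)-f(B)$. The value of a sequence or subgraph is that of its vertex set. Subtracting a constant, we assume $f(\varnothing)=0$. Then $f$ is subadditive, and

$$f(A)-f(B)\le f(A\mid B)\le f(A)-f(C)\qquad\text{whenever } C\subseteq A\cap B. \tag{1}$$

In asymptotic bounds, $\log x$ means $\log\max\{x,2\}$.

**Problem Definitions.** In **SO**, we are given a directed graph with non-negative lengths, vertices $x$ and $y$, and a budget $B$. The feasible solutions are the $x$–$y$ walks of length at most $B$. In **STO**, they are the out-trees with a given root and cost at most $B$. The radius of a rooted tree is its height. An unrooted undirected tree is rooted at its center.

**From Size to Radius.** We use the algorithm GreedyRadius [5, Theorem 3.1]. Suppose a subroutine gives a feasible $\alpha(k)$-approximation for rooted unit-cost instances on a graph $G$. With polynomially many calls to it on $G$, GreedyRadius returns a rooted tree with at most $4k$ edges and value at least $\frac12\alpha(r)\,\mathrm{OPT}$.

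**Lemma 2.1.** *Let $\alpha$ be non-increasing. In either directed or undirected graphs, a feasible $\alpha(k)$-approximation for the rooted unit-cost problem gives, with polynomial overhead, a feasible $\alpha(2r)/32$-approximation for the rooted and unrooted problems.*

*Proof.* Guess $r$ and the root. If $k<2r$, run the given algorithm. Otherwise, delete all vertices at distance more than $r$ from the root and run GreedyRadius.

An Euler tour of its output makes at most $8k+1$ vertex visits. Cut the tour into at most 16 runs of at most $\lfloor k/2\rfloor+1$ visits. Each run spans a subtree with at most $k/2$ edges. Take the most valuable one and join its top vertex to the root by a path with at most $r\le k/2$ edges. ∎

## 3 Track: Following Every Branch of an Implicit Tree

This section is purely combinatorial. Let $S\ge1$ and $J=2^S$. Let $\mathcal U$ be a rooted tree whose root is in layer $-1$ and whose other nodes are in layers $0,\dots,J-1$. Each non-root node belongs to one of $M$ *cells*. Nodes in the same cell are in the same layer, and siblings are in different cells. We access $\mathcal U$ by listing the children of a node together with their cells.

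For nodes $\sigma,\tau$ in the same layer, let $D(\sigma,\tau)$ be the distance from either node to their lowest common ancestor.

**Theorem 3.1.** *Track runs in time polynomial in $J$ and $M$ and returns a set $\mathcal T$ of nodes that contains the root. There is a map $\pi$ that sends every child of a node of $\mathcal T$ to a node of $\mathcal T$ in the same cell and has the following property. If $\tau_0$ is a child of the root, and $\tau_{j+1}$ is a child of $\pi(\tau_j)$ for $0\le j<m$, then*

$$\sum_{j=0}^{m}D(\tau_j,\pi(\tau_j))\le256JS.$$

### 3.1 Overview of Track

**Blocks.** Extend $\mathcal U$ above its root by a path reaching layer $-J$. For $0\le s\le S$ and a node $a$ in layer $(q-1)2^s$, where $q$ is an integer, the *block* $(a,s)$ consists of the descendants of $a$ in the layers $q2^s,\dots,(q+1)2^s-1$. We call these layers its *window*, $s$ its *scale*, and $a$ its *anchor*. We identify blocks by their pairs, even when they are empty. We also define the block $(a,-1)=\{a\}$.

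A node $\sigma$ in layer $j\ge0$ lies in exactly one block $X_s(\sigma)$ of each scale. The anchor of this block is in layer $h_s(j)=(\lfloor j/2^s\rfloor-1)2^s$, and we set $h_{-1}(j)=j$. Thus

$$2^s\le j-h_s(j)<2^{s+1}\qquad(0\le s\le S). \tag{2}$$

All these nodes share the same block of scale $S$, the *top block*.

A block $X=(a,s)$ with $s\ge1$ splits into *sub-blocks* of scale $s-1$. A sub-block is *early* or *late* according to which half of the window it occupies. The sub-blocks of a block of scale 0 are its singletons, and we call them all late.

The *predecessor* of $X=(a,s)$ is $X^-=(a,s-1)$. Its window ends just before that of $X$ begins. For $s\ge1$, the definitions give the following facts.

- Distinct sub-blocks of $X$ have distinct predecessors.
- If $Y$ is an early sub-block of $X$, then $Y^-$ is a late sub-block of $X^-$.
- If $Y$ is a late sub-block of $X$, then $Y^-$ is a late sub-block of an early sub-block of $X$.

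**Weights.** Set

$$R=\max\{2,\lceil M^{1/S}\rceil\},\qquad K=(R+2)(2R+3).$$

Then $K\le R^5$ and $\max\{J,M\}\le R^S\le JM$.

Each non-root node of $\mathcal T$ has a *level* in $\{-1,\dots,S\}$. For a block $X$ of scale $s$, let $\operatorname{own}(X)$ count the nodes of $\mathcal T\cap X$ with level at least $s$. A block whose window is in the negative layers has weight $w(X)=1$. Any other singleton block has weight $\operatorname{own}(X)$. Every remaining block has weight

$$w(X)=\operatorname{own}(X)+w(X^-)/K.$$

Weights always refer to the current state of $\mathcal T$. A positive weight is at least $K^{-(S+1)}$.

**Potentials.** The *potential* of a node $\sigma$ in layer $j\ge0$ is

$$\Phi(\sigma)=\sum_{s=0}^{S}\bigl(h_{s-1}(j)-h_s(j)\bigr)\log_R w(X_s(\sigma)),$$

with $\log_R0=-\infty$. We say that $X_s(\sigma)$ *holds* the integer positions in $(h_s(j),h_{s-1}(j)]$. So $\Phi(\sigma)$ adds one logarithm for each of $j+J<2J$ positions.

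A node $\sigma\in\mathcal T$ *dominates* a node $\tau\notin\mathcal T$ if they are in the same cell and

$$\Phi(\sigma)\ge\Phi(\tau)+D(\sigma,\tau)/8.$$

This can be tested exactly by comparing products of rationals.

Track starts with $\mathcal T$ containing only the root, calls Visit on the top block, and returns $\mathcal T$.

```
Algorithm 1: Visit(X), for a block X of scale s ≥ 0
1  loop                               // one iteration is a pass
2     delete from T every node of X with level < s
3     if s ≥ 1 then
4        Visit(Y) for each early sub-block Y of X
5        Visit(Y) for each late sub-block Y of X
6     else if w(X) > 0 then
7        for each τ in X \ T, in turn:
8           if no node dominates τ, insert τ into T with level −1
9     let Z be the set of nodes of T ∩ X with level s − 1
10    if |Z| > R·w(X), raise all nodes of Z to level s
11    else return
```

A pass is *successful* if the test in Line 10 holds. A successful pass increases $\operatorname{own}(X)$, so every call terminates. We will see that calls on blocks of weight zero do nothing, and the implementation skips them.

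### 3.2 Analysis of Track

We use two locality properties, both immediate from the definitions.

- **(L1)** The weight $w(X)$ is constant during a pass of $X$, until Line 10.
- **(L2)** Visit$(Y)$ changes only nodes of $Y$. The weights of $Y$ and of the blocks inside it depend only on nodes in $Y$ or in layers before its window. Hence, once Visit$(Y)$ returns, these weights stay fixed for the rest of the calling pass.

**Balance of the Weights.** Call a block $X$ of scale $s\ge0$ *balanced* if:

- its early sub-blocks have total weight at most $(2R+3)\,w(X)$;
- its late sub-blocks have total weight at most $(R+2)\,w(X)$;
- all its sub-blocks are balanced.

Singletons are balanced by convention. Blocks in the negative layers are balanced, since each half contains at most one sub-block.

**Lemma 3.2.** *Every call Visit$(X)$ has the following properties.*

1. *If a pass has weight $w$ and ends with $|Z|=g$, then the sub-blocks of $X$ end the pass with total weight at most $(R+5)(w+g)$.*
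2. *When the call returns, $X$ is balanced.*
3. *If $w(X)=0$ when the call starts, then the call changes nothing, and all its recursive calls are on blocks of weight zero.*

*Proof.* We prove these properties by induction on the scale, assuming that $X^-$ is balanced when the call starts. This assumption holds for the top block.

At the end of a pass, the values $\operatorname{own}(Y)$ of the sub-blocks sum to $\operatorname{own}(X)+g\le w+g$. In the last pass, $g\le Rw$. This proves (1) and (2) for scale 0.

Let $s\ge1$. The predecessors of the early sub-blocks are sub-blocks of $X^-$, so they are balanced. By induction and (L2), the early sub-blocks become balanced and stay so during the pass. The predecessors of the late sub-blocks are then balanced, so induction applies to the late sub-blocks too.

Let $A_1$ and $A_2$ be the total weights of the early and late sub-blocks at the end of the pass. The facts about predecessors give

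$$A_1\le w+g+\frac{R+2}{K}\,w(X^-)\le(R+3)w+g,$$

$$A_2\le w+g+\frac{R+2}{K}A_1=w+g+\frac{A_1}{2R+3}.$$

Adding these proves (1). When $g\le Rw$, they give $A_1\le(2R+3)w$ and $A_2\le(R+2)w$, which proves (2).

For (3), note that $X$ is not the top block, whose weight is positive. When the call starts, every node of $\mathcal T\cap X$ has survived Line 2 of the calling pass and so has level above $s$. Thus $w(X)=0$ implies $\mathcal T\cap X=\varnothing$ and $w(X^-)=0$. For $s=0$, nothing is inserted. For $s\ge1$, the early sub-blocks have weight zero because $X^-$ is balanced. By induction their calls change nothing, so the late sub-blocks also have weight zero. ∎

By (3), a node examined in Line 8 has finite potential.

**Size of the Weights.** The next lemma is the key step. If a node is deleted and later inserted again, we regard it as a new node. Let $\Phi^0(\sigma)$ be the potential of $\sigma$ at its insertion.

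**Lemma 3.3.** *Suppose that, at some moment, $\sigma$ and $\tau$ are in the same cell and are both counted by $\operatorname{own}(X)$ for a block $X$. If $\sigma$ was inserted before $\tau$, then $\Phi^0(\tau)\ge\Phi^0(\sigma)+\frac14$.*

*Proof.* Let $s$ be the scale of $X$. For $0\le i\le S$, let $P_i$ be the pass of $X_i(\sigma)$ during which $\sigma$ was inserted, and let $w_i$ be its weight. We bound $w(X_i(\sigma))$ at the moment $\tau$ is inserted. If $P_i$ is still running, this weight is $w_i$ by (L1).

Suppose $P_i$ has ended. We claim that it raised $\sigma$ to level $i$. No later pass can do so, because each later pass of $X_i(\sigma)$ first deletes the nodes of level below $i$. So it is enough to show that $\sigma$ reaches level $i$.

- If $i\le s$, this holds because $\sigma$ is counted by $\operatorname{own}(X)$.
- If $i>s$, then $X_i(\sigma)=X_i(\tau)$. Hence $\tau$ is inserted in a later pass of this block, and $\sigma$ survived Line 2 of that pass.

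Thus $P_i$ raised more than $Rw_i$ nodes, including $\sigma$, to level $i$. Later operations of scale at most $i$ do not affect these nodes. Operations of larger scale treat them all alike. They therefore remain in $\mathcal T$ as long as $\sigma$ does, and $w(X_i(\sigma))>Rw_i$ when $\tau$ is inserted.

Let $j$ be the common layer of $\sigma$ and $\tau$, and let $D=D(\sigma,\tau)$. The nodes are not siblings, so $2\le D\le J$. Let $t$ be the largest scale with $j-h_t(j)<D$. By (2), we have $0\le t<S$ and

$$D\le j-h_{t+1}(j)<2^{t+2}\le4\bigl(j-h_t(j)\bigr).$$

For $i\le t$, the blocks $X_i(\sigma)$ and $X_i(\tau)$ have different anchors. So $P_i$ has ended before $\tau$ is inserted. These blocks hold $j-h_t(j)>D/4$ positions, and each such position has gained at least 1 in $\Phi(\sigma)$. No position has lost anything.

Hence $\Phi(\sigma)\ge\Phi^0(\sigma)+D/4$ when $\tau$ is inserted. Since $\sigma$ does not dominate $\tau$ at that moment,

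$$\Phi^0(\tau)>\Phi(\sigma)-D/8\ge\Phi^0(\sigma)+D/8\ge\Phi^0(\sigma)+\tfrac14.\qquad∎$$

**Lemma 3.4.** *At all times, every block satisfies $\operatorname{own}(X)\le N:=R^{10S}$, and hence $w(X)\le2N$.*

*Proof.* Consider the first operation after which the bound on $\operatorname{own}$ fails. It is an execution of Line 10, so every node was inserted while the bound held. At those times, all positive weights satisfied $-10S\le\log_Rw\le11S$. All values $\Phi^0$ therefore lie in an interval of length $42JS$.

By Lemma 3.3, $\operatorname{own}(X)$ counts at most $168JS+1$ nodes per cell. Thus

$$\operatorname{own}(X)\le M(168JS+1)\le R^{2S}(168S+1)\le N,$$

a contradiction. ∎

**Running Time of Track.**

**Lemma 3.5.** *Track runs in time polynomial in $J$ and $M$.*

*Proof.* Consider a call that returns with weight $\bar w>0$. Each successful pass changes the weight from $w$ to $w+g>3w$. The last pass has $w+g\le(R+1)\bar w$. So the values $w+g$ sum to at most $(R+3)\bar w$ over all passes of the call.

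By Lemma 3.2(1), the weights with which its direct recursive calls return sum to at most $(R+5)^2\bar w$. At every scale, the return weights of all calls therefore sum to at most $(R+5)^{2S}\cdot2N$.

Each call that is not skipped returns with weight at least $K^{-(S+1)}$. It makes $O(S)$ passes, since a successful pass multiplies the weight by more than $R$. Hence there are $R^{O(S)}=(JM)^{O(1)}$ passes in total.

A pass of scale 0 examines at most $M$ nodes, so $|\mathcal T|$ is always polynomial. A block has positive weight only if its anchor is a node of $\mathcal T$ or an ancestor of one. We can therefore list these blocks and compute their weights in polynomial time. ∎

**Switching Distance of Track.** From now on, weights and potentials refer to the final state unless stated otherwise. The top block is balanced, so every non-root node of $\mathcal T$ has finite potential.

**Lemma 3.6.** *Every child $\tau$ of the root has $\Phi(\tau)\ge-5J$. If $\sigma\in\mathcal T$ is in layer $j\ge0$ and $\tau$ is a child of $\sigma$, then $\Phi(\tau)\ge\Phi(\sigma)-10\cdot2^t$, where $2^t$ is the largest power of two dividing $j+1$.*

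*Proof.* For a child of the root, each of its blocks has a predecessor of weight 1. Each of its $J$ positions thus contributes at least $-\log_RK\ge-5$.

For the second claim, note that $t<S$. For $s\le t$ we have $h_s(j)=j+1-2^{s+1}$ and $h_s(j+1)=j+1-2^s$. For $s>t$, the blocks of $\sigma$ and $\tau$ coincide. Passing from $\sigma$ to $\tau$ therefore has three effects.

- For $s<t$, the positions held by $X_s(\sigma)$ pass to $X_{s+1}(\tau)$. The predecessor of the latter block is $X_s(\sigma)$, so the weight falls by a factor of at most $K$.
- The positions held by $X_t(\sigma)$ pass to $X_{t+1}(\sigma)$. By balance, the weight falls by a factor of at most $2R+3\le K$.
- The new position $j+1$ is held by $X_0(\tau)$. Its weight is at least $1/K$ because $\sigma\in\mathcal T$.

Exactly $2^{t+1}$ positions are affected, and each costs at most 5. ∎

**Lemma 3.7.** *Every child $\tau$ of a node of $\mathcal T$ is either in $\mathcal T$ or dominated by a node of $\mathcal T$.*

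*Proof.* Consider the last pass of the top block. Inside it, take the last pass of $X_{S-1}(\tau)$, and continue down to the last pass of $X_0(\tau)$. None of these passes is successful. By (L1) and (L2), the weights of the blocks $X_s(\tau)$ already have their final values during the innermost pass.

These weights are positive by Lemma 3.6. So at some moment in that pass, $\tau$ is in $\mathcal T$ or is dominated by some $\sigma\in\mathcal T$.

We claim that no node present at this moment is deleted later. Any later deletion happens within a call Visit$(Y)$, where $Y$ is a sub-block of some $X_s(\tau)$ whose turn in the current pass has not yet come. The nodes now in $\mathcal T\cap Y$ survived Line 2 of that pass. They have level at least $s$, so Visit$(Y)$ does not delete them.

Levels never decrease, so no weight ever falls below its value at this moment. Thus $\tau$ remains in $\mathcal T$, or $\sigma$ remains in $\mathcal T$ and still dominates it. ∎

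*Proof of Theorem 3.1.* The running time is given by Lemma 3.5. Let $\pi(\tau)=\tau$ if $\tau\in\mathcal T$, and otherwise let $\pi(\tau)$ be a node that dominates $\tau$. In both cases,

$$\Phi(\pi(\tau))\ge\Phi(\tau)+D(\tau,\pi(\tau))/8.$$

Follow the potential along $\tau_0,\pi(\tau_0),\tau_1,\pi(\tau_1),\dots$. It starts at $-5J$ or more, and by Lemma 3.4 it never exceeds $22JS$. The largest powers of two dividing $1,\dots,J-1$ sum to $JS/2$. By Lemma 3.6, the steps to children therefore lose at most $5JS$ in total. Hence

$$\tfrac18\sum_jD(\tau_j,\pi(\tau_j))\le22JS+5J+5JS\le32JS.\qquad∎$$

## 4 Logarithmic Approximations for Walks and Undirected Trees

### 4.1 Small Integer Lengths

Let $\ell:V\times V\to\mathbb Z_{\ge0}\cup\{\infty\}$ satisfy $\ell(v,v)=0$ and the triangle inequality. It need not be symmetric. The *length* of a sequence $(v_1,\dots,v_j)$ is $\sum_i\ell(v_i,v_{i+1})$. Entries may repeat, and $|\sigma|$ denotes the number of entries of $\sigma$.

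**Lemma 4.1.** *Given integers $b\ge0$ and $k\ge2$, we can find, in time polynomial in $n$, $b$, and $k$, a sequence of length at most $b$ with the following property. Its value is at least $f(P)/(1030\lceil\log_2k\rceil)$ for every sequence $P$ of length at most $b$ with at most $k$ entries.*

*Proof.* Let $S=\lceil\log_2k\rceil$ and $J=2^S$. Fix $P=(p_1,\dots,p_m)$ with $f(P)>0$. We try every positive value $\theta=2^if(v)/(515JS)$ with $v\in V$ and $0\le i\le S$, and keep the best result. By subadditivity, one of these values satisfies

$$f(P)/2\le515JS\,\theta\le f(P). \tag{3}$$

Let $\mathcal U$ be the prefix tree of all sequences that have at most $J$ entries, have length at most $b$, and whose first $i$ entries have value at least $i\theta$ for every $i$. The cell of a sequence records its last vertex, its length, and its number of entries. There are at most $n(b+1)J$ cells.

Run Track on $\mathcal U$. If $\mathcal T$ contains a sequence with $J$ entries, its value is at least $J\theta\ge f(P)/(1030S)$, and we are done. Suppose it contains none.

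We define sequences $\rho_0,\dots,\rho_m\in\mathcal T$, starting with the empty sequence $\rho_0$. To obtain $\rho_i$, start from $\sigma=\rho_{i-1}$. While $f(\sigma p_i)\ge(|\sigma|+1)\theta$, replace $\sigma$ by $\pi(\sigma p_i)$. Here $\sigma p_i$ is $\sigma$ with $p_i$ appended. Let $\rho_i$ be the final $\sigma$.

This process is well defined. Throughout it, a nonempty $\sigma$ ends at some $p_{i'}$ with $i'\le i$ and is no longer than $(p_1,\dots,p_{i'})$. Appending $p_i$ preserves this by the triangle inequality, and $\pi$ preserves it because it preserves cells. So $\sigma p_i$ is a node of $\mathcal U$ whenever the loop condition holds. Each step adds an entry, so there are fewer than $J$ steps overall.

The stopping condition and the bound $f(\rho_i)\ge|\rho_i|\theta$ give

$$f(p_i\mid\rho_i)<\theta,\qquad f(\rho_i)<(|\rho_i|+1)\theta.$$

Let $\lambda_i$ be the longest common prefix of $\rho_{i-1}$ and $\rho_i$, and let $d_i=|\rho_i|-|\lambda_i|$. If $\rho_i\ne\rho_{i-1}$, then $d_i\ge1$, and (1) gives

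$$f(\rho_i\mid\rho_{i-1})\le f(\rho_i)-f(\lambda_i)<(d_i+1)\theta\le2d_i\theta.$$

If $\rho_i=\rho_{i-1}$, this marginal value is zero.

View the process as a walk in the tree $\mathcal U$. A step from $\sigma$ through $\tau=\sigma p_i$ to $\pi(\tau)$ descends $1+D(\tau,\pi(\tau))$ edges. Getting from $\rho_{i-1}$ to $\rho_i$ requires descending at least $d_i$ edges. Theorem 3.1 thus gives $\sum_id_i\le J+256JS$.

Let $U$ be the set of all vertices in $\rho_1,\dots,\rho_m$. By submodularity,

$$f(P)\le f(U)+\sum_if(p_i\mid U)\le\sum_if(\rho_i\mid\rho_{i-1})+\sum_if(p_i\mid\rho_i).$$

The right side is less than $2(J+256JS)\theta+J\theta\le515JS\,\theta$. This contradicts (3). ∎

### 4.2 Arbitrary Lengths

We round the *excess* of a walk rather than its length, following Blum et al. [3] and Bansal et al. [2].

*Proof of Theorem 1.2.* Assume $k\ge2$. Let $d$ denote shortest-path distance, and put $\beta(v)=d(x,v)+d(v,y)$. Let $W$ be a feasible walk containing $Q$. Guess a vertex $z$ of $W$ that maximizes $\beta$, and set

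$$\Delta=B-\beta(z)\ge0,\qquad V'=\{v:\beta(v)\le\beta(z)\}.$$

Split $W$ at an occurrence of $z$. The vertices of $Q$ on one of the two parts have value at least $f(Q)/2$. We also run the algorithm on the reversed graph with $x$ and $y$ exchanged, so we may assume it is the first part.

On $V'$, define

$$e(u,v)=d(u,v)+d(x,u)-d(x,v).$$

This function is non-negative, vanishes when $u=v$, and satisfies the triangle inequality. The first part of $W$ has length at most $B-d(z,y)$, so its $e$-length is at most $\Delta$. Let $P$ list the vertices of $Q$ on this part in order of first appearance. Then $P$ also has $e$-length at most $\Delta$.

Conversely, take any sequence $(v_1,\dots,v_j)$ in $V'$ of $e$-length at most $\Delta$. Joining $x,v_1,\dots,v_j,y$ by shortest paths gives a walk of length at most $\Delta+\beta(v_j)\le B$. So the sequence extends to a feasible walk.

If $\Delta>0$, set $\ell(u,v)=\lceil k\,e(u,v)/\Delta\rceil$. If $\Delta=0$, set $\ell(u,v)=0$ when $e(u,v)=0$, and $\ell(u,v)=\infty$ otherwise. In both cases $\ell$ satisfies the triangle inequality, and $P$ has $\ell$-length at most $2k$.

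Apply Lemma 4.1 with $b=2k$. The output has $e$-length at most $2\Delta$. Cut it after its longest prefix of $e$-length at most $\Delta$. Both resulting sequences have $e$-length at most $\Delta$, and one has at least half the value. Extend that one to a feasible walk. ∎

### 4.3 Undirected Trees

*Proof of Theorem 1.1.* If no root is prescribed, guess one. An Euler tour of the optimal tree is a closed walk from the root of cost at most $2B$. Take its longest prefix of cost at most $B$, omit the next edge, and reverse the remainder. This gives two walks from the root, each of cost at most $B$, that together visit every vertex of the tree.

Guess the last vertex of the more valuable walk, and apply Theorem 1.2 with parameter $k+1$. The edges of the returned walk contain a tree on the same vertices, of cost at most $B$. This gives the factor $\Omega(1/\log k)$. For unit costs, Lemma 2.1 turns it into $\Omega(1/\log r)$. ∎

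In *Polymatroid Steiner Tree*, $f$ is integer-valued, and we seek a cheapest tree of value $F=f(V)$. *Group Steiner Tree* is the case where $f$ counts the groups that a tree meets.

**Corollary 4.2.** *In undirected graphs with edge costs, Polymatroid Steiner Tree has a polynomial time algorithm whose cost is $O(\log\min\{n,F\}\cdot\log F)$ times the optimum.*

*Proof.* Guess a vertex of an optimal tree, and guess its cost to within a factor of two from above. Some set of at most $\min\{n,F\}$ of its vertices has value $F$. Repeatedly run the preceding algorithm on the current marginal function, with this root and budget. By Theorem 1.2, each round gains an $\Omega(1/\log\min\{n,F\})$ fraction of the missing value. ∎

To show that Theorem 1.1 is nearly tight, we use a result of Grandoni, Laekhanukit, and Li [15]. Assume the Projection Game Conjecture and $\mathrm{NP}\not\subseteq\bigcap_{0<\varepsilon<1}\mathrm{ZPTIME}(2^{n^\varepsilon})$. Then Group Steiner Tree on inputs of size $n$ cannot be approximated within $o(\log^2n/\log\log n)$ in quasi-polynomial time. Passing to unit costs is a standard step, also used in [8].

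**Proposition 4.3.** *Under these assumptions, **CSM** has no quasi-polynomial time $\omega(\log\log n/\log n)$-approximation.*

*Proof.* Given a Group Steiner Tree instance, guess $B$ between its optimum and twice its optimum. Delete the edges of cost above $B$. Replace each remaining edge of cost $c$ by a path with $1+\lfloor cn/B\rfloor$ edges.

The optimal tree now has at most $k=2n$ edges, and any tree with $m$ edges corresponds to cost at most $mB/n$. Guess a vertex of the optimal tree and delete all vertices at distance more than $k$ from it.

Run a $1/\gamma$-approximation for **CSM** repeatedly, with $f$ counting the groups not yet covered. Join each output to the guessed vertex by a shortest path. After $O(\gamma\log n)$ rounds all groups are covered, at cost $O(\gamma\log n)\,B$. So $\gamma=\Omega(\log n/\log\log n)$. ∎

## 5 MenuTree: Directed Trees Within the Budget

We pay for the root in advance and add the cost of every other vertex to its incoming arcs. So only arcs have costs, which we denote by $c$. In this section, $g$ is a monotone submodular function on arc sets with $g(\varnothing)=0$.

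A *$(u,v)$-piece* is an arc set in which $v$ and all endpoints of arcs are reachable from $u$. The empty set is a $(u,u)$-piece. A *$(u,v)$-tree* is an out-tree that is rooted at $u$ and contains $v$.

Fix an integer $L\ge1$ and set

$$q=\lceil k^{1/L}\rceil,\qquad p=11q,\qquad m=2pL.$$

Define $\gamma_0=1$ and $\gamma_i=(1+1/L)(\gamma_{i-1}+m)$. Then $\gamma_L\le3(1+Lm)=O(L^2k^{1/L})$.

### 5.1 Overview of MenuTree

The call MenuTree$(i,g,u,v,\theta)$, with $\theta>0$, either fails or returns a $(u,v)$-piece of value at least $\theta$. For $i=0$, it returns a cheapest such piece with at most one arc, if there is one. For $i\ge1$, it takes three steps.

1. **Build menus.** For all vertices $a,z$ and all $t\in\{0,\dots,m+p\}$, build a menu $(a,z,t)$. For $t=0$, its only item is a cheapest $a$–$z$ path. For $t\ge1$, start with $X=\varnothing$. While $g(X)<t\theta$, call MenuTree$(i-1,\,g(\cdot\mid X),\,a,\,z,\,t\theta/m)$, put the result on the menu, and add its arcs to $X$. Discard the menu if a call fails or the path does not exist. A menu has at most $m$ items. Its *price* is the largest cost of an item.

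2. **Choose a skeleton.** A *skeleton* is an abstract out-tree with at most $p$ arcs whose nodes are labeled by vertices, possibly with repetition. Its root has label $u$, and some node has label $v$. Each arc with end labels $a,z$ is assigned a surviving menu $(a,z,t)$, and the values $t$ must sum to at least $m+p$. Find a skeleton of minimum total price, or fail if there is none.

3. **Choose items.** Start with $Y=\varnothing$. For each arc of the skeleton in turn, add to $Y$ the item of its menu with the largest marginal value. Return $Y$.

Step 2 is a polynomial time dynamic program. Its state records the root label, the number of arcs, the sum of the values $t$ capped at $m+p$, and whether the label $v$ occurs. A transition attaches one subtree to the root of another by a single arc.

### 5.2 Analysis of MenuTree

**Theorem 5.1.** *Any output of MenuTree$(i,g,u,v,\theta)$ is a $(u,v)$-piece of value at least $\theta$. If some $(u,v)$-tree $T$ has at most $q^i$ arcs and $g(T)\ge\gamma_i\theta$, then the call succeeds and its output costs at most $c(T)$. For $i=L$, the running time is $(nL)^{O(L)}$.*

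**Partitioning the Optimal Solution.** We use a standard decomposition in the style of Frederickson [12].

**Lemma 5.2.** *Let $s\ge1$ be an integer, and let $T$ be a $(u,v)$-tree with at most $qs$ arcs. There is a labeled out-tree with at most $p$ arcs, root label $u$, and a node labeled $v$, together with a partition of the arcs of $T$ into one part per abstract arc. The part for an arc with end labels $a,z$ is an $(a,z)$-tree with at most $s$ arcs.*

*Proof.* Process $T$ from the leaves upward. Mark a vertex if at least $s$ arcs can be reached from it without passing through a previously marked vertex. These arc sets are disjoint, so at most $q$ vertices are marked. Add $u$ and $v$, and close the set under lowest common ancestors. The resulting set $C$ has at most $2q+3$ vertices.

A *branch* consists of an arc leaving a vertex of $C$ and all arcs reachable from its head along arcs whose tails are outside $C$. The branches partition the arcs of $T$, and each has at most $s$ arcs. By the closure property, a branch contains at most one vertex of $C$ besides its top.

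A branch with top $a$ that contains another vertex $z\in C$ becomes an abstract arc from $a$ to $z$. There are $|C|-1$ such branches.

At each $a\in C$, merge the remaining branches into groups of at most $s$ arcs until no two groups can be merged. Each group becomes an abstract arc from $a$ to a new leaf labeled $a$. At most one group per vertex has $s/2$ arcs or fewer, so there are at most $|C|+2q$ groups. The total number of parts is at most $6q+5\le p$. ∎

*Proof of Theorem 5.1.* The case $i=0$ is immediate. Let $i\ge1$ and use induction.

**Value.** The chosen items join along the skeleton to form a $(u,v)$-piece. Suppose that $g(Y)<\theta$ at the end, and hence throughout Step 3. A menu $(a,z,t)$ has at most $m$ items, and their union $X$ satisfies $g(X)\ge t\theta$. Its best item therefore adds at least

$$g(X\mid Y)/m\ge(g(X)-g(Y))/m\ge(t-1)\theta/m.$$

Summing over at most $p$ arcs gives $g(Y)\ge(m+p-p)\theta/m=\theta$, a contradiction.

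**Cost.** Apply Lemma 5.2 to $T$ with $s=q^{i-1}$. Let $T_e$ be the part for an abstract arc $e$ with end labels $a,z$, and set

$$t_e=\min\left\{m+p,\ \left\lfloor\frac{m\,g(T_e)}{(\gamma_{i-1}+m)\theta}\right\rfloor\right\}.$$

If $t_e\ge1$, every recursive call for the menu $(a,z,t_e)$ has $g(X)<t_e\theta$. By (1),

$$g(T_e\mid X)\ge g(T_e)-t_e\theta\ge\gamma_{i-1}\,t_e\theta/m.$$

By induction, each such call succeeds with cost at most $c(T_e)$. So the menu survives and has price at most $c(T_e)$. The same clearly holds if $t_e=0$.

Either some $t_e$ equals $m+p$, or subadditivity gives

$$\sum_et_e\ge\frac{m\gamma_i}{\gamma_{i-1}+m}-p=m+p.$$

Hence there is a skeleton of price at most $c(T)$, and the output costs no more than that.

**Running Time.** Each call does polynomial work and makes at most $n^2(m+p)m$ recursive calls. Since $q\le n$, the total time is $(nL)^{O(L)}$. ∎

*Proof of Theorem 1.3.* Guess $k$ and set $L=\lceil1/\varepsilon\rceil$. Let $v_0$ be the root. For an arc set $H$, let $g(H)$ be the marginal value of the heads of $H$ with respect to $\{v_0\}$.

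Run MenuTree$(L,g,v_0,v_0,\theta)$ for every positive $\theta=2^jf(v\mid v_0)/\gamma_L$ with $v\in V$ and $0\le j\le\lceil\log_2n\rceil$. Keep the best output within the budget, or the root alone if there is none.

Let $T^*$ be optimal. If $g(T^*)=0$, the root alone is optimal. Otherwise, one choice has $g(T^*)/2\le\gamma_L\theta\le g(T^*)$. By Theorem 5.1, its output costs at most $c(T^*)$ and has value at least $g(T^*)/(2\gamma_L)$.

The output contains an out-tree rooted at $v_0$ on the same vertices. This tree is a feasible $\Omega(\varepsilon^2/k^\varepsilon)$-approximation. For unit costs, apply Lemma 2.1. ∎

## 6 Related Work

**Submodular Orienteering.** Recursive greedy [7] guesses a midpoint at each of $\log k$ levels, and this causes its quasi-polynomial running time. Rohwedder and Zenklusen [21] use $O(1/\varepsilon)$ levels and combine segments by dynamic programming or LP rounding.

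Rohwedder [20] is closest to our main result. He measures progress by value, computes paths to all destinations together, and lets many destinations share a prefix. Section 4.1 uses these ideas as well. His recursion loses a polylogarithmic factor at each level. Our analysis instead charges every change of prefix additively to one potential.

Chekuri et al. [8] reduce submodular maximization over common bases of two matroids to **SO** with a constant loss. Theorem 1.2 therefore gives a polynomial time $\Omega(1/\log n)$-approximation for that problem too.

**Group and Polymatroid Steiner Tree.** With $F$ groups, the classical polynomial time ratio in general graphs is $O(\log^2n\log F)$. It comes from the rounding of Garg, Konjevod, and Ravi [13] combined with tree embeddings. For polymatroids, the ratio is $O(\log^{2+\varepsilon}n\log F)$ [4]. Corollary 4.2 improves both. The polylogarithmic hardness of these problems goes back to Halperin and Krauthgamer [16].

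**Budgeted Out-Trees.** For vertex costs, D'Angelo et al. [11] obtain an $\Omega(\delta^3/\sqrt B)$-approximation that exceeds the budget by a factor of $1+\delta$. D'Angelo and Delfaraz [10] give another bicriteria bound for coverage functions.

Recursions of depth $1/\varepsilon$ appear in [4, 5, 6]. There, subtrees are joined by extra paths, which increase the cost. MenuTree keeps the shape of the tree and so adds no cost. Bamas, Li, and Rohwedder [1] obtain similar trade-offs for dynamic programs with linear side constraints by LP rounding.

**Logarithmic Potentials.** Summing logarithms of subtree sizes is the idea behind the analysis of splay trees [22]. Subtree sizes also set the learning rates in the algorithm of Coester and Lee [9] for metrical task systems. These works suggested the form of $\Phi$. In our setting the tree is not given in advance, and the potential itself decides which nodes are created.

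## 7 Conclusions

Logarithmic approximations for **SO** and for undirected **CSM** can be computed in polynomial time. For directed rooted trees, a $k^{-\varepsilon}$ approximation needs no budget violation, even with arbitrary costs.

Two questions remain. The first is whether polynomial time allows the factor $\Omega(\log\log k/\log k)$, which is known in quasi-polynomial time. The second is whether a practical algorithm achieves a logarithmic factor. The exponent in the running time of Track is large, and we have not tried to reduce it.
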